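\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{question}{Question}[section]
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand\cu{\underline{C}}
\newcommand\du{\underline{D}}
\newcommand\hw{{\underline{Hw}}}
\newcommand\z{{\mathbb{Z}}}
\newcommand\hh{\mathcal{H}om}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\End{End}
\DeclareMathOperator\co{Cone}
\DeclareMathOperator\add{add}
\DeclareMathOperator\proj{proj}
\numberwithin{equation}{subsection}

\begin{document}

\title{On negative classes and smashing localizations in weighted categories: the boundedness and telescope conjectures}
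\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Subcategories of a weighted triangulated category are well understood when they are generated by cones of morphisms in the heart. We show that two finiteness statements expected to hold beyond this case are false for finite-dimensional algebras, over every field.

First, a subcategory can have a weight structure whose heart is much larger than the ambient one. For each $m$ we construct an algebra of finite global dimension with $54$ simple modules, together with a module that has no self-extensions and has at least $m$ pairwise non-isomorphic indecomposable summands. So Happel's boundedness conjecture fails already for partial tilting modules and presilting complexes, and no function of the number of simple modules can serve as a bound.

Second, the telescope conjecture fails for the derived category of an $18$-dimensional algebra of global dimension $2$. This also gives a counterexample to the Krause--Solberg conjecture on cotorsion pairs.
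\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a finite-dimensional algebra with $n$ simple modules. Let $T$ be a finite-dimensional $A$-module with $\Ext^r_A(T,T)=0$ for all $r>0$, and write $|T|$ for the number of its pairwise non-isomorphic indecomposable summands. The boundedness conjecture of Happel (see \cite{hap} and \cite{eno}) predicts that $|T|\le n$. We will prove that $|T|$ is not bounded by any function of $n$, even for algebras given by quivers without oriented cycles.

This problem belongs to the theory of weight structures, due to Bondarko \cite{bws} and, independently, to Pauksztello \cite{pau}. The category $\cu=K^b(\proj A)$ has a bounded weight structure $w$ whose heart $\hw=\proj A$ has $n$ indecomposable objects. An object without positive self-extensions is called {\it negative} (or {\it presilting}). Its summands form the heart of a weight structure on the thick subcategory $\du$ that they generate.

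Bondarko and Sosnilo \cite{bs} study the localization $\cu\to\cu/\du$ when $\du$ is generated by objects of length at most one, that is, by cones of $\hw$-morphisms. In this case $w$ descends to the quotient. If the generators lie in $\hw$, then $w$ also restricts to $\du$, and they prove that the heart of the quotient lifts to $\hw$. The $n$ indecomposable objects of $\hw$ are then shared between $\du$ and $\cu/\du$. One would like to know what survives of this picture when nothing is assumed about lengths.

\begin{question}\label{q}
Let $A$ be a finite-dimensional algebra with $n$ simple modules.

1. Suppose that a thick subcategory of $K^b(\proj A)$ has a bounded weight structure of its own. Does its heart have at most $n$ indecomposable objects?

2. Suppose that a localization of the unbounded derived category $D(A)$ is smashing, i.e., that its right adjoint respects coproducts. Is its kernel generated by objects of $K^b(\proj A)$?
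\end{question}

Both questions have positive answers ``in length one''. A negative object of length at most one is a summand of a negative generator, by the Bongartz completion (\cite{bon}, \cite{aih}), and a negative generator has exactly $n$ indecomposable summands \cite{ai}. For longer objects a completion need not exist. This was shown for modules by Rickard and Schofield \cite{rs} and for complexes by Liu and Zhou \cite{lz}. Krah's phantom \cite{krah} even gives negative objects with $n$ summands that do not generate; see Kalck \cite{kal}. These examples do not violate the inequality in Question \ref{q}(1).

Question \ref{q}(2) is the telescope conjecture for $D(A)$. Krause and \v S\v tov\'\i\v cek \cite{ks} proved it for hereditary rings, where every smashing localization is a localization by cones of $\hw$-morphisms. It also holds for commutative noetherian rings \cite{nee}. Keller's counterexample \cite{kel} is a non-noetherian commutative ring, and we know of no earlier counterexample among finite-dimensional algebras.

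We answer both questions in the negative, over an arbitrary field.

\begin{theoa}
For every $m\ge 1$ there exist a finite-dimensional algebra $A$, given by a quiver with $54$ vertices and no oriented cycles, and a finite-dimensional $A$-module $T$ of projective dimension at most $8$, such that $\Ext_A^r(T,T)=0$ for all $r>0$ and $|T|\ge m$.
\end{theoa}

\begin{theob}
There exists an $18$-dimensional algebra $B$ of global dimension $2$, with three simple modules, such that $D(B)$ has a smashing localization whose kernel is not generated by compact objects.
\end{theob}

The algebras in Theorem A have finite global dimension. So the theorem is unrelated to a possible failure of the Auslander--Reiten conjecture, which would contradict the boundedness conjecture only through modules of infinite projective dimension. In Theorem B the global dimension is the smallest possible, by \cite{ks}.

Both proofs start from an observation of Neeman, Ranicki, and Schofield \cite{nrs}: algebras with three vertices have very complicated localizations by cones of $\hw$-morphisms. For Theorem A we take such a localization whose heart has $m$ indecomposable objects after idempotent completion. It gives $m$ modules whose only obstruction to negativity is $\Ext^2$. The Euler form shows that these groups cannot simply be removed. The main new step is to glue two copies of the algebra along a complex of bimodules that trades them for extensions of {\it non-positive} degree. This doubles the number of vertices, whatever $m$ is. A last step turns negative complexes into modules. For Theorem B we use a localization containing an idempotent ideal that no compact object can detect.

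The paper is organized as follows. In \S\ref{sprel} we fix notation and recall what we need about weight structures. Theorem A is proved in \S\ref{sneg} and Theorem B in \S\ref{stel}; these two sections are independent. In \S\ref{sappl} we give applications to restrictions of weight structures, to cotorsion pairs, and to smooth projective varieties.

\section{Preliminaries}\label{sprel}

In \S\ref{snot} we introduce notation and collect standard facts on bimodules.

In \S\ref{sws} we recall weight structures and their behaviour under localization.

\subsection{Some notation and lemmas}\label{snot}

\begin{itemize}
\item We fix a field $k$, and write $V^*$ for the dual of a vector space $V$. Modules are right modules, complexes are cohomological, and paths in a quiver are composed from left to right.

\item For an algebra or dg algebra $\Lambda$, its derived category is $D(\Lambda)$. For a finite-dimensional algebra $B$, we write $D^b(B)$ for the bounded derived category of finite-dimensional modules. The Hom-complex of two dg modules is denoted by $\hh$.

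\item A finite-dimensional (dg) algebra $\Lambda$ is {\it directed with $n$ vertices} if it has orthogonal idempotents $e_1,\dots,e_n$ (cocycles of degree $0$) with sum $1$, such that $e_a\Lambda e_a=ke_a\neq 0$ and $e_a\Lambda e_b=0$ for $a>b$. An ordinary directed algebra is given by a quiver with $n$ vertices and no oriented cycles. Its global dimension is less than $n$.

\item For $B$-modules $X,Y$ we regard $Z(X,Y)=\Hom_k(X,Y)$ as a module over $B^e=B^{op}\otimes_k B$.
\end{itemize}

\begin{lem}\label{lstd}
Let $B$ be a directed algebra of global dimension at most $2$. All modules below are finite-dimensional.

1. For a $B^e$-module $Z$ there is a complex $\nu^{-1}Z$ of finitely generated projective $B^e$-modules, concentrated in degrees $0,\dots,4$, with an isomorphism $\Hom(\nu^{-1}Z,N)\cong\Hom(N,Z)^*$ natural in $N\in D^b(B^e)$.

2. For $W\in D^b(B^e)$ we have $\Hom(X\otimes^L_BW,Y[r])\cong\Hom(W,Z(X,Y)[r])$, naturally in all arguments.

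3. $\Ext^*_{B^e}(Z(X,Y),Z(X',Y'))\cong\Ext^*_B(X',X)\otimes_k\Ext_B^*(Y,Y')$.
\end{lem}
\begin{proof}
The simple $B^e$-modules are tensor products of simple modules over the two factors, so $B^e$ has global dimension at most $4$. To obtain assertion 1, apply the inverse Nakayama functor to an injective resolution of $Z$ of length $4$; the isomorphism is Serre duality \cite{hapb}. Assertion 2 is the tensor-Hom adjunction. Assertion 3 is the K\"unneth formula for $Z(X,Y)=X^*\otimes_kY$.
\end{proof}

\subsection{Weight structures and their localizations (reminder)}\label{sws}

\begin{defi}
A {\it weight structure} $w$ on a triangulated category $\cu$ is a pair of retract-closed classes $\cu_{w\le0}\subset\cu_{w\le0}[1]$ and $\cu_{w\ge0}\supset\cu_{w\ge0}[1]$ with two properties. There are no non-zero morphisms from $\cu_{w\le0}$ to $\cu_{w\ge0}[1]$, and every object $M$ fits into a distinguished triangle $X\to M\to Y\to X[1]$ with $X\in\cu_{w\le0}$ and $Y\in\cu_{w\ge0}[1]$.

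The {\it heart} $\hw$ is $\cu_{w\le0}\cap\cu_{w\ge0}$. Objects of $\cu_{w\ge0}[i]\cap\cu_{w\le0}[j]$ have {\it length} at most $j-i$, and $w$ is {\it bounded} if all objects have finite length. We say that $w$ {\it restricts} to a triangulated subcategory if intersecting both classes with it gives a weight structure. An exact functor is {\it weight-exact} if it respects both classes.

An object $M$ is {\it negative} if $\Hom(M,M[r])=0$ for all $r>0$.
\end{defi}

\begin{pr}\label{pw}
Let $\cu$ be an idempotent complete $k$-linear triangulated category with finite-dimensional Hom-spaces.

1. If $M$ is negative, then the thick subcategory generated by $M$ has a bounded weight structure with heart $\add M$.

2. If $w$ is a bounded weight structure on $\cu$, then the indecomposable objects of $\hw$ form a basis of $K_0(\cu)$.

3. Let $w$ be a weight structure on $\cu$, and let $\du$ be the triangulated subcategory generated by the cones of a set $S$ of $\hw$-morphisms. Then $\cu/\du$ has a weight structure for which the localization functor is weight-exact. Its heart is the retract-closure in $\cu/\du$ of the additive localization of $\hw$ by $S$.
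\end{pr}
\begin{proof}
For assertions 1 and 2 see \S4.3 and \S5.3 of \cite{bws}, and Theorem 2.27 of \cite{ai}. For assertion 3 see \S2.3 of \cite{bs}.
\end{proof}

We will need explicit models for objects of bounded length.

\begin{defi}\label{dcell}
Let $\Lambda$ be a directed dg algebra that is {\it non-positive}, i.e., $\Lambda^r=0$ for $r>0$. A dg $\Lambda$-module is a {\it cell module of length at most $\ell$} if its underlying graded module is a finite direct sum of modules $e_a\Lambda[s]$ with $0\le s\le \ell$. Thus its generators lie in degrees $-\ell,\dots,0$.
\end{defi}

The differential of a generator involves only generators of larger degree. Hence a cell module $N$ has a finite filtration with subquotients $e_a\Lambda[s]$, and $\Hom_{D(\Lambda)}(N,N'[r])=H^r\hh(N,N')$ for every dg module $N'$.

\section{On the size of negative classes}\label{sneg}

In \S\ref{sseed} we construct many modules without first extensions over an algebra with three vertices.

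In \S\ref{sglue} we glue two copies of this algebra to obtain a negative object with many summands.

In \S\ref{smod} we convert it into a module and prove Theorem A.

\subsection{Separated families}\label{sseed}

\begin{defi}
Finite-dimensional $B$-modules $X_1,\dots,X_m$ form a {\it separated family} if $\End(X_i)=k$, $\Hom(X_i,X_j)=0$ for $i\ne j$, and $\Ext^1(X_i,X_j)=0$ for all $i,j$.
\end{defi}

Let $B_m$ be the algebra with vertices $1,2,3$, arrows $x_1,\dots,x_m\colon1\to2$ and $y_1,\dots,y_m\colon2\to3$, and relations $x_iy_j=0$ for $i\ne j$. It is directed, so its global dimension is at most $2$. Put
$$X_i=e_1B_m\Big/\bigoplus_{a\ne i}x_aB_m.$$
This module has the basis $e_1,x_i,x_iy_i$.

\begin{lem}\label{lseed}
The $B_m$-modules $X_1,\dots,X_m$ form a separated family.
\end{lem}
\begin{proof}
Write $B=B_m$. The definition of $X_i$ gives an exact sequence
$$0\to\Hom(X_i,X_j)\to X_je_1\to\bigoplus_{a\ne i}\Hom(x_aB,X_j)\to\Ext^1(X_i,X_j)\to0 .$$
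Since $x_aB\cong e_2B/\sum_{b\ne a}y_bB$, the space $\Hom(x_aB,X_j)$ consists of those elements of $X_je_2=kx_j$ that are killed by all $y_b$ with $b\ne a$. It is one-dimensional for $a=j$ and zero otherwise. So the middle arrow is $k\to0$ for $i=j$. For $i\ne j$ it is an isomorphism $k\to k$, because $e_1x_j\neq0$ in $X_j$.
\end{proof}

\begin{rema}
1. This family comes from a weight-exact localization. Let $S$ consist of the two morphisms of projective modules given by $\sum x_i$ and $\sum y_i$. Once they are inverted, the relations say that the $x_i=y_i$ are orthogonal idempotents with sum $1$. By Proposition \ref{pw}(3), the heart of the quotient becomes $\proj(k^m)$ after idempotent completion. The $X_i$ correspond to the simple $k^m$-modules.

2. For $m\geq 2$ the object $\bigoplus X_i$ is not negative. Indeed, the $X_i$ have the same dimension vector, so the Euler characteristic $\chi(X_i,X_j)$ does not depend on $i,j$. This forces $\Ext^2(X_i,X_j)\ne0$ for $i\ne j$.
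\end{rema}

\subsection{Gluing away the second extensions}\label{sglue}

Throughout this subsection $B$ is a directed algebra with $n$ vertices and global dimension at most $2$, and $X_1,\dots,X_m$ is a separated family of $B$-modules. Put
$$H^r_{ij}=\Ext^r_B(X_i,X_j),\qquad Z_{ij}=Z(X_i,X_j),\qquad Z_\Delta=\bigoplus_l Z_{ll}.$$
We use Greek letters for pairs of indices. By Lemma \ref{lstd}(3), the bimodules $Z_\alpha$ also form a separated family.

An element $g\in H^r_{ij}$ induces $g^*\colon Z_{jj}\to Z_{ij}[r]$, and $f\in H^r_{ij}$ induces $f_*\colon Z_{ii}\to Z_{ij}[r]$. Composing with the projections of $Z_\Delta$, we obtain
$$\kappa^r\colon H^r_{ij}\oplus H^r_{ij}\to\Hom(Z_\Delta,Z_{ij}[r]),\qquad (g,f)\mapsto g^*-f_*.$$
By Lemma \ref{lstd}(3), the target is the degree $r$ part of $\bigoplus_lH^*_{il}\otimes H^*_{lj}$. Hence
\begin{equation}\label{ekappa}
\kappa^0\text{ is surjective and }\kappa^2\text{ is bijective.}
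\end{equation}
The target also has a part in degree $4$. We have to remove it without changing degree $2$ and without creating anything new in non-negative degrees. The following lemma is the tool for this.

\begin{lem}\label{lapp}
Let $N\in D^b(B^e)$ and $d\in\z$. For every $\alpha$ choose a subspace $U_\alpha\subset\Hom(N,Z_\alpha[d])$. Then there is a morphism $q\colon Q\to N$, where $Q$ is a finite direct sum of objects $\nu^{-1}Z_\alpha[d]$, such that the following holds for all $\beta$.

1. $\Hom(Q,Z_\beta[r])=0$ for $r>d$ and for $r=d-1$.

2. The map $q^*\colon\Hom(N,Z_\beta[d])\to\Hom(Q,Z_\beta[d])$ is surjective with kernel $U_\beta$.
\end{lem}
\begin{proof}
For each $\alpha$ choose a basis of the space of functionals on $\Hom(N,Z_\alpha[d])$ that vanish on $U_\alpha$. By Lemma \ref{lstd}(1), each basis element $\lambda$ corresponds to a morphism $q_\lambda\colon\nu^{-1}Z_\alpha[d]\to N$. Let $q$ be the morphism with components $q_\lambda$, for all $\alpha$ and $\lambda$.

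1. We have $\Hom(\nu^{-1}Z_\alpha[d],Z_\beta[r])\cong\Ext^{d-r}(Z_\beta,Z_\alpha)^*$. This vanishes for $d-r<0$ and for $d-r=1$.

2. Let $f\colon N\to Z_\beta[d]$. By the naturality of Serre duality, $fq_\lambda$ corresponds to the functional $g\mapsto\lambda(g[d]\circ f)$ on $\Hom(Z_\beta,Z_\alpha)$. This space is zero for $\alpha\ne\beta$, and it is spanned by the identity for $\alpha=\beta$. So $q^*$ sends $f$ to the tuple of its values $\lambda(f)$, where $\lambda$ runs through the basis chosen for $\beta$.
\end{proof}

\begin{pr}\label{pW}
There exist a complex $W$ of finitely generated projective $B^e$-modules, concentrated in degrees $-2,\dots,3$, and a morphism $\phi\colon W\to Z_\Delta$ with the following property. For all $i,j$ the composite
$$\rho^r=\phi^*\circ\kappa^r\colon H^r_{ij}\oplus H^r_{ij}\to\Hom(W,Z_{ij}[r])$$
is surjective for $r=0$ and bijective for $r\ge1$.
\end{pr}
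\begin{proof}
Fix a pair $\beta$ and write $T^r(N)=\Hom(N,Z_\beta[r])$. The constructions below do not depend on $\beta$.

Apply Lemma \ref{lapp} with $N=Z_\Delta$, $d=2$, and all $U_\alpha=0$. We get $q_2\colon Q_2\to Z_\Delta$ such that $T^2(Z_\Delta)\to T^2(Q_2)$ is bijective, and $T^r(Q_2)=0$ for $r=1$ and $r>2$.

Apply the lemma again with $N=Q_2$ and $d=0$, taking for $U_\alpha$ the image of $q_2^*\colon\Hom(Z_\Delta,Z_\alpha)\to\Hom(Q_2,Z_\alpha)$. We get $q_0\colon Q_0\to Q_2$. The $l$-th component of $q_2$ lies in $U_{ll}$, so $q_2q_0=0$. Thus $q_2$ extends to a morphism $\phi$ from $W=\co(q_0)$ to $Z_\Delta$. By Lemma \ref{lstd}(1), $Q_2$ lies in degrees $-2,\dots,2$ and $Q_0[1]$ lies in degrees $-1,\dots,3$. Hence $W$ lies in the required degrees.

Consider the exact sequences
$$T^{r-1}(Q_2)\to T^{r-1}(Q_0)\to T^r(W)\to T^r(Q_2)\to T^r(Q_0).$$
We know that $T^r(Q_0)=0$ for $r=-1$ and $r>0$, and that $T^0(Q_2)\to T^0(Q_0)$ is surjective with kernel $U_\beta$. Therefore $T^0(W)\cong U_\beta$, and $T^r(W)\cong T^r(Q_2)$ for $r\ge1$. So $\phi^*$ is surjective in degree $0$ and bijective in degree $2$, while $T^r(W)=0$ for $r=1$ and $r>2$. Since $H^r_{ij}=0$ for $r\ne0,2$, the assertion follows from \eqref{ekappa}.
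\end{proof}

\begin{theo}\label{tglue}
There exist a non-positive directed dg algebra $\Lambda$ with $2n$ vertices, an idempotent $\varepsilon\in\Lambda$ with $\varepsilon\Lambda\varepsilon=B$, and cell modules $N_1,\dots,N_m$ of length at most $8$ such that the following holds.

1. $N_i\varepsilon\cong X_i$ in $D(B)$.

2. The object $\bigoplus_iN_i$ is negative in $D(\Lambda)$.
\end{theo}
\begin{proof}
Take $W$ and $\phi$ from Proposition \ref{pW}, and put $V=W[3]$. This complex lies in degrees $-5,\dots,0$. So
$$\Lambda=\begin{pmatrix}B&V\\0&B\end{pmatrix}$$
is a non-positive directed dg algebra with $2n$ vertices. Let $\varepsilon$ be the unit of the upper left corner. A dg $\Lambda$-module $N$ is the same as a triple $(X,Y,\mu)$, where $X=N\varepsilon$ and $Y=N(1-\varepsilon)$ are complexes of $B$-modules and $\mu\colon X\otimes_BV\to Y$ is a chain map.

Represent the component $\phi_i\colon W\to Z_{ii}$ of $\phi$ by a chain map. By adjunction and shifting it gives $\mu_i\colon X_i\otimes_BV\to X_i[3]$. Put
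$$M_i=(X_i,\,X_i[3],\,\mu_i).$$

1. We resolve $M_i$ by a cell module. For a bounded complex $P$ of finitely generated projective $B$-modules put $P^\sharp=(P,P\otimes_BV,\mathrm{id})$ and $P^\flat=(0,P,0)$. Then
\begin{equation}\label{eadj}
\hh(P^\sharp,(X,Y,\mu))=\hh_B(P,X),\qquad\hh(P^\flat,(X,Y,\mu))=\hh_B(P,Y).
\end{equation}
Choose a projective resolution $P_i\to X_i$ in degrees $-2,\dots,0$. The complex $P_i\otimes_BV$ consists of projective $B$-modules and lies in degrees $-7,\dots,0$. Since $P_i[3]\to X_i[3]$ is a surjective quasi-isomorphism, $\mu_i$ lifts to a chain map $\tilde\mu_i\colon P_i\otimes_BV\to P_i[3]$. Define
\begin{equation}\label{eN}
N_i=\co\bigl((P_i\otimes_BV)^\flat\longrightarrow P_i^\sharp\oplus P_i[3]^\flat\bigr),
\end{equation}
where the two components of the arrow are the inclusion and $-\tilde\mu_i$. The generators of $N_i$ lie in degrees $-8,\dots,0$.

The obvious map $P_i^\sharp\oplus P_i[3]^\flat\to M_i$ kills the image of this arrow, so it induces a map $N_i\to M_i$. On first components this is $P_i\to X_i$. On second components the arrow in \eqref{eN} is injective with cokernel $P_i[3]$. Hence $N_i\to M_i$ is a quasi-isomorphism, and assertion 1 holds.

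2. Apply $\hh(-,M_j)$ to \eqref{eN}. By \eqref{eadj} and Lemma \ref{lstd}(2), we obtain exact sequences
$$(H^{r-1}_{ij})^{\oplus2}\to\Hom(W,Z_{ij}[r-1])\to\Hom(N_i,M_j[r])\to(H^r_{ij})^{\oplus2}\to\Hom(W,Z_{ij}[r]).$$
The outer arrows send $(g,f)$ to the class corresponding to $\mu_j\circ(g\otimes V)-f\circ\mu_i$. Under the adjunction this class is $g^*\phi_j-f_*\phi_i$, up to signs of the two terms. So these arrows are $\rho^{r-1}$ and $\rho^r$, up to signs that do not affect injectivity or surjectivity. For $r\ge1$ the first is surjective and the second is injective, by Proposition \ref{pW}. Hence $\Hom(N_i,N_j[r])\cong\Hom(N_i,M_j[r])=0$.
\end{proof}

\begin{rema}\label{rglue}
1. For the family of Lemma \ref{lseed}, the terms of the minimal resolutions $P_i$ do not depend on $i$. With this choice all the $N_i$ have the same class in the Grothendieck group of perfect $\Lambda$-modules. So negative objects with the same class need not be isomorphic, even when their direct sum is negative.

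2. Gluing along a bimodule is a standard operation; see for instance \cite{kl}. What matters here is the choice of $W$. Its dimension grows with $m$, but its amplitude and the number of vertices of $\Lambda$ do not. That Euler characteristics might be the only obstruction to such a construction was suggested by Efimov's version \cite{efi} of the Wall finiteness obstruction, although we do not use his results.
\end{rema}

\subsection{From negative objects to modules}\label{smod}

The next statement is a dg version of a known description of complexes of fixed size \cite{bsz}.

\begin{pr}\label{pmod}
Let $\Lambda$ be a non-positive directed dg algebra with $n$ vertices, and let $\ell\ge0$. Let $\mathcal E$ be the category of cell modules of length at most $\ell$, with chain maps of degree $0$ as morphisms. Then there exist a directed algebra $A$ with $n(\ell+1)$ vertices and a fully faithful functor $G$ from $\mathcal E$ to finite-dimensional $A$-modules such that the following holds for all $N,N'\in\mathcal E$.

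1. $G(N)$ has projective dimension at most $\ell$.

2. $\Ext^r_A(G(N),G(N'))\cong\Hom_{D(\Lambda)}(N,N'[r])$ for all $r\ge1$.
\end{pr}
\begin{proof}
Put $K_{a,0}=e_a\Lambda$, and $K_{a,s}=\co(\mathrm{id}_{e_a\Lambda})[s-1]$ for $1\le s\le\ell$. These modules lie in $\mathcal E$. Objects of $\mathcal E$ vanish in positive degrees, so
\begin{equation}\label{eK}
\Hom_{\mathcal E}(K_{a,s},N)=N^{-s}e_a\qquad(0\le s\le \ell).
\end{equation}
Let $K=\bigoplus K_{a,s}$, $A=\End_{\mathcal E}(K)$, and $G=\Hom_{\mathcal E}(K,-)$. By \eqref{eK}, $G$ preserves short exact sequences.

Again by \eqref{eK}, $\Hom_{\mathcal E}(K_{a,s},K_{b,s'})$ vanishes for $b>a$. For $b=a$ it is one-dimensional if $s\in\{s',s'-1\}$ and zero otherwise. So $A$ is directed with $n(\ell+1)$ vertices.

1. Let $N\in\mathcal E$. For each generator $g\in N^{-s}e_a$ take the corresponding morphism $K_{a,s}\to N$. Together they give a sequence
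\begin{equation}\label{esyz}
0\to\Omega N\to P\to N\to0,\qquad P\in\add K,
\end{equation}
that is split exact as a sequence of graded modules. As a graded module, $\Omega N$ has one generator of degree $-s+1$ for each generator of $N$ of degree $-s<0$. So $\Omega$ lowers the length by one. Cell modules of length $0$ belong to $\add K$. Thus $N$ has a resolution of length at most $\ell$ by objects of $\add K$, and $G$ turns it into a projective resolution of $G(N)$.

For $P\in\add K$ we have $\Hom_A(G(P),G(N'))=\Hom_{\mathcal E}(P,N')$. Applying this to the first two terms of the resolution shows that $G$ is fully faithful.

2. For $P\in\add K$ and $r\ge1$ we have $H^r\hh(P,N')=0$. Indeed, $K_{a,s}$ is contractible for $s\ge1$, and $N'$ vanishes in positive degrees. The sequence \eqref{esyz} gives a short exact sequence of complexes
$$0\to\hh(N,N')\to\hh(P,N')\to\hh(\Omega N,N')\to0 .$$
Hence $H^{r+1}\hh(N,N')\cong H^r\hh(\Omega N,N')$ for $r\ge1$, and $H^1\hh(N,N')$ is the cokernel of $H^0\hh(P,N')\to H^0\hh(\Omega N,N')$. The map of Hom-complexes is surjective, so coboundaries lift to coboundaries. This cokernel therefore equals the cokernel on $0$-cocycles, that is, the cokernel of
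$$\Hom_{\mathcal E}(P,N')\to\Hom_{\mathcal E}(\Omega N,N').$$
Since $G$ is exact and fully faithful, this is $\Ext^1_A(G(N),G(N'))$. The case $r>1$ follows by dimension shifting on both sides.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem \ref{tglue} to the family of Lemma \ref{lseed}. We get a dg algebra $\Lambda$ with $6$ vertices and cell modules $N_1,\dots,N_m$ of length at most $8$. Proposition \ref{pmod} then gives a directed algebra $A$ with $6\cdot9=54$ vertices. The module $T=\bigoplus_iG(N_i)$ has projective dimension at most $8$, and $\Ext^r_A(T,T)=0$ for $r>0$.

It remains to count summands. By the Krull--Schmidt theorem for graded modules, a summand of a cell module is a cell module. So $N_i$ is a direct sum of indecomposable objects of $\mathcal E$. The functor $N\mapsto N\varepsilon\in D(B_m)$ is additive and sends $N_i$ to the indecomposable object $X_i$. Hence $N_i$ has an indecomposable summand $N_i'$ with $N'_i\varepsilon\cong X_i$. The $N'_i$ are pairwise non-isomorphic because the $X_i$ are. As $G$ is fully faithful, the $G(N_i')$ are $m$ pairwise non-isomorphic indecomposable summands of $T$.
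\end{proof}

\begin{rema}
We have not tried to minimize the numbers $54$ and $8$. The boundedness conjecture holds in projective dimension at most $1$ by \cite{bon}, and our argument does not locate the first projective dimension in which it fails. Also, $A$ depends on $m$. We do not know whether a single algebra can have negative objects with arbitrarily many indecomposable summands.
\end{rema}

\section{On smashing localizations}\label{stel}

In \S\ref{sideal} we describe an idempotent ideal that finitely generated projective modules cannot detect.

In \S\ref{sB} we transport it to an algebra with three vertices and prove Theorem B.

\subsection{An idempotent ideal}\label{sideal}

Consider the group $\z[\frac12]\rtimes\z$. We write its elements as $x^bt^n$, with $b\in\z[\frac12]$, $n\in\z$, and $tx^bt^{-1}=x^{2b}$. Its group algebra $R$ is a skew Laurent polynomial ring in $t$ over a commutative domain. So $R$ is a two-sided Ore domain; let $F$ be its skew field of fractions.

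Let $L\subset R$ be the subalgebra spanned by the $x^bt^n$ with $b\ge0$. Let $I\subset L$ be the ideal spanned by those with $b>0$. Then $I^2=I$ and $L/I=k[t^{\pm1}]$.

A {\it differential module} is a module $X$ with an endomorphism $d$ such that $d^2=0$. It is {\it acyclic} if $\ker d=\operatorname{im}d$. A complex gives a differential module by summing its terms.

\begin{lem}\label{lI}
1. If $M$ is a square matrix with entries in $I$, then $1+M$ is invertible over $F$.

2. Let $X$ be an acyclic differential module over a ring of finite global dimension, and suppose that its underlying module is projective. Then $X\cong Z\oplus Z$ with $d(z,z')=(z',0)$, for some projective module $Z$. In particular, $dh+hd=1$ for some endomorphism $h$.

3. Let $X$ be a differential $L$-module whose underlying module is free of finite rank. If $X/XI$ is acyclic, then so is $X\otimes_LF$.
\end{lem}
\begin{proof}
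1. Let $v$ be a non-zero row vector over $R$, and let $b$ be the least exponent of $x$ occurring in it. We have $x^{b'}t^n\cdot x^ct^l=x^{b'+2^nc}t^{n+l}$. So all exponents of $x$ in $vM$ are larger than $b$, and $v(1+M)\ne0$. Every row vector over $F$ has the form $s^{-1}v$ with $s\in R$ and $v$ a row vector over $R$. Hence $1+M$ has zero left kernel over the skew field $F$, and it is invertible.

2. The module $Z=\ker d$ fits into an exact sequence $0\to Z\to X\to Z\to0$. It is its own syzygy and has finite projective dimension. So it is projective, and the sequence splits.

3. By assertion 2, $X/XI$ has a contracting homotopy. Lift it to an endomorphism $h$ of $X$. Then $dh+hd$ is congruent to $1$ modulo $I$, so it is an automorphism of $X\otimes_LF$ by assertion 1. It commutes with $d$ and induces zero on homology. Hence the homology of $X\otimes_LF$ vanishes.
\end{proof}

\begin{rema}
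As in Keller's example \cite{kel}, the mechanism is an idempotent ideal that behaves like a radical. The point of $L$ is that it is finitely generated, by $x$ and $t^{\pm1}$, and that the single relation $tx=x^2t$ makes $I$ idempotent. A relation of the same kind underlies the simple radical ring of S\k{a}siada and Cohn \cite{sc}.
\end{rema}

\subsection{The counterexample}\label{sB}

Following the recipe of \cite{nrs}, we encode the relation $tx=x^2t$ in a quiver. Let $B$ be the algebra with vertices $1,2,3$, arrows $a,t_1,x_1\colon1\to2$ and $b,t_2,x_2,z\colon2\to3$, and relations
$$r_1=at_2-t_1b,\quad r_2=ax_2-x_1b,\quad r_3=az-x_1t_2,\quad r_4=t_1x_2-x_1z .$$
Its dimension is $3+7+(12-4)=18$, and its global dimension is $2$.

Define a homomorphism $B\to M_3(L)$ as follows. It sends $e_i$ to the matrix unit $E_{ii}$. It sends $a,t_1,x_1$ to $E_{12},tE_{12},xE_{12}$, and $b,t_2,x_2,z$ to $E_{23},tE_{23},xE_{23},xtE_{23}$. The four relations are respected, the last one because $tx=x^2t$. Composing, we obtain homomorphisms from $B$ to
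$$C=M_3(L/I)=M_3(k[t^{\pm1}])\qquad\text{and}\qquad C'=M_3(F).$$

\begin{lem}\label{lepi}
The multiplication $C\otimes^L_BC\to C$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
The relations are linearly independent combinations of paths from $1$ to $3$. So $B$ has the standard projective bimodule resolution of length $2$, with generators $[i]$ for the vertices, $[\alpha]$ for the arrows, and $[r_j]$ for the relations. Its differential sends $[\alpha]$ to $\alpha[j]-[i]\alpha$ for an arrow $\alpha\colon i\to j$. It sends a relation $\sum c\,\alpha\beta$ to $\sum c\,([\alpha]\beta+\alpha[\beta])$.

Tensor this resolution with $C$ on both sides, and multiply by $E_{11}$ on both sides. We get a complex of free modules over $k[u^{\pm1},v^{\pm1}]$, where $u$ and $v$ are the left and right actions of $t$. The arrows $x_1,x_2,z$ vanish in $C$, so the differential is
\begin{gather*}
[a]\mapsto[2]-[1],\quad[b]\mapsto[3]-[2],\quad[t_1]\mapsto u[2]-v[1],\quad[t_2]\mapsto u[3]-v[2],\\
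[x_1],\ [x_2],\ [z]\mapsto0,\qquad [r_1]\mapsto v[a]+[t_2]-[t_1]-u[b],\\
[r_2]\mapsto[x_2]-[x_1],\quad[r_3]\mapsto[z]-v[x_1],\quad[r_4]\mapsto u[x_2].
\end{gather*}
Since $u$ is invertible, the span of $[r_2],[r_3],[r_4]$ maps isomorphically onto the span of $[x_1],[x_2],[z]$. We can also cancel $[r_1]$ against $[t_2]$, $[a]$ against $[2]$, and $[b]$ against $[3]$. What remains is $[t_1]\mapsto(u-v)[1]$. This is a resolution of $k[t^{\pm1}]$, as required.
\end{proof}

By Lemma \ref{lepi} and \cite{gl}, restriction of scalars $D(C)\to D(B)$ is fully faithful. It respects coproducts. So $-\otimes^L_BC\colon D(B)\to D(C)$ is a smashing localization; denote its kernel by $\mathcal K$. Let $J$ be the complex of $B$-bimodules $\co(B\to C)[-1]$.

\begin{theo}\label{ttel}
1. Let $X$ be a differential $B$-module whose underlying module is finitely generated and projective. If $X\otimes_BC$ is acyclic, then so is $X\otimes_BC'$.

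2. The object $J$ belongs to $\mathcal K$, but $J\otimes^L_BC'\ne0$.

3. The category $\mathcal K$ is not generated by compact objects of $D(B)$.
\end{theo}
\begin{proof}
1. The module $X\otimes_BM_3(L)E_{11}$ is free of finite rank over $L$. Apply Lemma \ref{lI}(3) to it.

2. We have $J\in\mathcal K$ by Lemma \ref{lepi}. Suppose that $J\otimes^L_BC'=0$. Then $C'\to C\otimes^L_BC'$ is a quasi-isomorphism of complexes of left $B$-modules. Since $x_1$ vanishes in $C$, it must act as zero on $C'$. This is false, because $x\ne0$ in $F$.

3. Compact objects are bounded complexes of finitely generated projective modules. By assertion 1, those that lie in $\mathcal K$ are killed by $-\otimes^L_BC'$. The same is then true for the localizing subcategory they generate. By assertion 2, this subcategory does not contain $J$.
\end{proof}

This proves Theorem B.

\section{Applications}\label{sappl}

In \S\ref{sres} we draw consequences of Theorem A for weight structures and tilting modules.

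In \S\ref{scot} we apply Theorem B to cotorsion pairs and to smooth projective varieties.

\subsection{On restricting weight structures}\label{sres}

\begin{coro}
Let $m>54$, let $A$ be the algebra given by Theorem A, and put $\cu=K^b(\proj A)$.

1. There is a thick subcategory $\du\subset\cu$ that has a bounded weight structure and satisfies $K_0(\du)\cong\z^m$, whereas $K_0(\cu)\cong\z^{54}$.

2. No bounded weight structure on $\cu$ restricts to $\du$.

3. There is an $A$-module $T'$ without self-extensions such that $|T'|=54$ and $T'$ is not a tilting module.
\end{coro}
\begin{proof}
Choose pairwise non-isomorphic indecomposable summands $T_1,\dots,T_m$ of $T$.

1. Let $\du$ be the thick subcategory generated by them, and apply Proposition \ref{pw}(1,2).

2. The heart of a restricted weight structure would have $m$ indecomposable objects, by Proposition \ref{pw}(2). It would lie in a heart with only $54$ of them.

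3. Put $T'=T_1\oplus\dots\oplus T_{54}$. If $T'$ were tilting, it would generate $\cu$. Then $\add(T'\oplus T_{55})$ would be the heart of a bounded weight structure on $\cu$, contradicting Proposition \ref{pw}(2).
\end{proof}

Over the complex numbers, modules as in assertion 3 can also be obtained from the examples of \cite{krah} and \cite{kal}, using complexes of fixed size. In that assertion we claim only the extension to all fields.

\subsection{On cotorsion pairs and smooth projective varieties}\label{scot}

The telescope conjecture for module categories is due to Krause and Solberg \cite{kso}; see also \cite{ast}. It concerns a complete hereditary cotorsion pair $(\mathcal X,\mathcal Y)$ in the category of all modules over an Artin algebra, with both classes closed under direct limits. It predicts that every module in $\mathcal X$ is a direct limit of finitely generated modules in $\mathcal X$.

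We keep the notation of \S\ref{sB}.

\begin{coro}
The Krause--Solberg conjecture fails for $\Gamma=B[d]/(d^2)$.
\end{coro}
\begin{proof}
A $\Gamma$-module $Y$ is a differential $B$-module. Let $\widetilde Y$ be the complex $\cdots\to Y\to Y\to\cdots$ with differential $d$; note that $\widetilde Y[1]\cong\widetilde Y$. The functor $Y\mapsto\widetilde Y$ is exact, and it has an exact left adjoint, which sums the terms of a complex.

Let $N$ be the sum of the terms of a bounded projective resolution of $J$ over $B$. The adjunction gives
$$\Ext^r_\Gamma(N,Y)\cong\Hom_{D(B)}(J,\widetilde Y[r])\qquad(r\ge1).$$
Put $\mathcal Y=\{Y:\Ext^1_\Gamma(N,Y)=0\}$. By periodicity, $Y\in\mathcal Y$ if and only if all these groups vanish, if and only if $\RHom_B(J,\widetilde Y)=0$. The last condition means that $\widetilde Y$ lies in the image of $D(C)$. This image is a localizing subcategory, so $\mathcal Y$ is closed under direct limits.

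Let $\mathcal X$ be the left $\Ext^1$-orthogonal of $\mathcal Y$. By the Eklof--Trlifaj theorem \cite[Chapter 6]{gt}, $(\mathcal X,\mathcal Y)$ is a complete cotorsion pair, and $\mathcal X$ consists of the summands of transfinite extensions of copies of $N$ and $\Gamma$. The pair is hereditary, since $\mathcal Y$ is also defined by the vanishing of all $\Ext^r_\Gamma(N,-)$ with $r\geq1$.

Let $\mathcal X'$ be the class of $\Gamma$-modules $X$ that are projective over $B$ and for which $X\otimes_BC$ is acyclic. It is closed under summands and extensions. It is closed under direct limits as well, because flat $B$-modules are projective. It contains $N$ and $\Gamma$, so $\mathcal X\subset\mathcal X'$.

Conversely, let $X\in\mathcal X'$. Choose an exact sequence $0\to Y\to X_1\to X\to0$ with $X_1\in\mathcal X$ and $Y\in\mathcal Y$. It splits over $B$, so $Y\in\mathcal X'$. As $B$ has finite global dimension, $\widetilde Y\otimes_BC$ computes the derived tensor product. Thus $\widetilde Y$ lies both in $\mathcal K$ and in the image of $D(C)$, and $Y$ is acyclic. By Lemma \ref{lI}(2), $Y\cong\Hom_B(\Gamma,Z)$ for some $B$-module $Z$. Hence $\Ext^1_\Gamma(X,Y)=\Ext^1_B(X,Z)=0$, and $X$ is a summand of $X_1$. So $\mathcal X=\mathcal X'$, and this class is closed under direct limits.

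By Theorem \ref{ttel}(1), $X\otimes_BC'$ is acyclic for each finitely generated $X\in\mathcal X$, and therefore for each direct limit of such modules. By Theorem \ref{ttel}(2), $N\otimes_BC'$ is not acyclic, although $N\in\mathcal X$.
\end{proof}

\begin{coro}
Over any algebraically closed field there is a smooth projective variety $X$ such that $D(\operatorname{Qcoh}X)$ has a smashing localization whose kernel is not generated by perfect complexes.
\end{coro}
\begin{proof}
Orlov \cite{orl} proved that every directed algebra is the endomorphism algebra of the sum $\mathcal V$ of a strong exceptional collection of vector bundles on some smooth projective variety $X$. Apply this to $B$.

The functor $\Phi=\RHom(\mathcal V,-)\colon D(\operatorname{Qcoh}X)\to D(B)$ has a fully faithful left adjoint and respects coproducts. It also respects compact objects, since $X$ is proper and $B$ has finite global dimension. So it has a right adjoint that is fully faithful and respects coproducts. Hence the composite of $\Phi$ with $-\otimes^L_BC$ is a smashing localization, and $\Phi$ maps its kernel onto $\mathcal K$. If this kernel were generated by perfect complexes, then $\mathcal K$ would be generated by compact objects. This contradicts Theorem \ref{ttel}(3).
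\end{proof}

\begin{rema}
The kernel in the last corollary is not a tensor ideal, so the tensor form of the telescope conjecture for noetherian schemes is not affected. The algebra $\Gamma$ is not self-injective, and we do not decide the telescope conjecture for stable categories of self-injective algebras.
\end{rema}

\end{document}
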